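\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\EM}{\mathbb{E}_{\mathrm{MM}}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Macdonald measures from coloured stochastic vertex models\\ and their Airy sheet limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We roll the coloured stochastic six vertex model into a half-cylinder, so that a turn around the cylinder raises the colour of a path by one and changes the column rapidities by a factor $q$. We show that the colours of the paths leaving the half-cylinder encode the entire Macdonald measure, for all $q,t\in(0,1)$. In the totally asymmetric limit we obtain the joint law, at the origin, of all max-plus powers of the Airy sheet on a half-line. They form the upper envelope of a Poisson process of lines whose intensity is the square of the Hastings--McLeod function. In the symmetric limit we find that the excursion lengths of the interchange permutation across a cut are distributed as independent geometric variables.
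\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Most exact results on the Kardar--Parisi--Zhang (KPZ) universality class beyond free fermions come from two sources. One is the theory of Macdonald processes of Borodin--Corwin \cite{BC}, which has two parameters $q,t$ and computes averages by means of difference operators. The other is the theory of stochastic vertex models, going back to Gwa--Spohn \cite{GS}, which has one quantization parameter and relies on the Yang--Baxter equation.

In 2016, Borodin \cite{Bor} discovered that the two theories share a family of averages. Let $h$ be the height function at one point of the stochastic six vertex model with quantization parameter $t$, and let $\lambda$ be a random partition from a suitable Macdonald measure. Then
\begin{equation}\label{eq:borodin}
\E\, e_r(1,t,\dots,t^{h-1})=\EM\, e_r(q^{\lambda_1}t^{N-1},\dots,q^{\lambda_N}),\qquad r\ge0,
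\end{equation}
where $e_r$ are the elementary symmetric polynomials. At $q=t$ the right-hand side is an average over a determinantal point process, which makes \eqref{eq:borodin} a basic tool for asymptotics, cf.\ \cite{BO}. The identity also raises two questions. The parameter $q$ is absent from the vertex model, so what does it mean there? And what corresponds to the other symmetric polynomials, which are needed to determine the law of $\lambda$? Structural explanations are known in special cases: for $q=0$ by Borodin--Bufetov--Wheeler \cite{BBW}, and for a companion of the case $q=t$ by Imamura--Mucciconi--Sasamoto \cite{IMS}.

A larger supply of observables is offered by the \emph{coloured} vertex models \cite{KMMO,BW1}. Borodin--Wheeler \cite{BW} computed averages of products of $t$-binomial coefficients in coloured height functions, and Bufetov--Korotkikh \cite{BK} computed general joint $t$-moments. The KPZ scaling limit of the coloured six vertex model \cite{ACH} is the \emph{Airy sheet} $\cS(x,y)$ of Dauvergne--Ortmann--Vir\'ag \cite{DOV}. Its known descriptions go through last passage problems in the Airy line ensemble \cite{DOV,DS}. The explicit laws that we have seen in the literature concern the functionals $\sup_{x,y}(f(x)+\cS(x,y)+g(y))$, see \cite{MQR}, and those that reduce to them by shift invariance \cite{BGW,Dau}.

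The goal of this paper is to answer both questions above by means of colours, and to deduce from the answer an explicit law for a family of functionals that compose the Airy sheet with itself. We now describe the results.

Fix integers $N,M\ge1$, parameters $0\le t<1$ and $0<q\le1$, and positive \emph{rapidities} $x_1,\dots,x_N$, $y_1,\dots,y_M$ with $x_iy_j<1$. Extend the second family by
\[
y_{j+M}=q\,y_j,\qquad j\ge1.
\]
Consider the half-strip with rows $1,\dots,N$, numbered upwards, and columns $1,2,\dots$. Its edges carry colours from $\{0,1,2,\dots,\infty\}$, where $\infty$ stands for an empty edge. Suppose that the vertex in row $i$ and column $j$ receives the colour $\alpha$ from the left and $\beta$ from below. It emits colours according to a random \emph{gate}, chosen independently at each vertex:
\begin{equation}\label{eq:gates}
\begin{array}{c|c|c|c}
\text{gate}&\text{cross}&\text{sort}&\text{turn}\\ \hline
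(\text{top},\text{right})&(\beta,\alpha)&(\max(\alpha,\beta),\min(\alpha,\beta))&(\alpha,\beta)\\ \hline
\text{probability}&t\,p(x_iy_j)&(1-t)\,p(x_iy_j)&1-p(x_iy_j)
\end{array}
\qquad p(z)=\frac{1-z}{1-tz}.
\end{equation}
This is the coloured stochastic six vertex model, with smaller colours having priority. What is new is the boundary condition:
\begin{itemize}
\item all $N$ edges entering from the left have colour $0$;
\item the colour entering column $j$ from below equals one plus the colour leaving column $j+M$ at the top.
\end{itemize}
For any choice of gates exactly one colouring satisfies these rules, see Section \ref{ssec:glued}. We call it the \emph{glued model}. The top edges of the first $M$ columns are not glued to anything, and we call them the \emph{outputs}. Set
\[
h_k=N-\#\{\text{outputs of colour}<k\},\qquad N\ge h_1\ge h_2\ge\dots\ge0.
\]
Thus $h_1$ is the usual height function: it counts the paths that cross the first $M$ columns from left to right. These paths are fed back into the same gates with a lower priority, and $h_2$ of them again fail to reach an output, and so on.

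For a partition $\mu$ with conjugate $\mu'$, define the observable
\begin{equation}\label{eq:obs}
\OO_\mu(h)=\prod_{k\ge1}t^{\mu'_{k+1}(h_k-\mu'_k)}\binom{h_k-\mu'_{k+1}}{\mu'_k-\mu'_{k+1}}_t
\end{equation}
if $h_k\ge\mu'_k$ for all $k$, and $\OO_\mu(h)=0$ otherwise. It has the same shape as the observables of \cite{BW}. Let $\EM$ denote the expectation over the Macdonald measure, which gives a partition $\lambda$ a weight proportional to $P_\lambda(x_1,\dots,x_N;q,t)\,Q_\lambda(y_1,\dots,y_M;q,t)$. Write $P_\mu(\,\cdot\,;t^{-1})$ for the Hall--Littlewood polynomial with parameter $t^{-1}$, and $n(\mu)=\sum_i(i-1)\mu_i$. Here is our main result.

\begin{thm}\label{thm:main}
Let $0<q,t<1$, and put $z_i=q^{\lambda_i}t^{N-i}$. For every partition $\mu$,
\begin{align}
\E\,\OO_\mu(h)&=t^{-n(\mu)}\,\EM\,P_\mu(z_1,\dots,z_N;t^{-1}),\label{eq:main}\\
\PP(h=\mu')&=t^{-n(\mu)}\,\EM\Bigl[P_\mu(z_1,\dots,z_N;t^{-1})\prod_{i=1}^N(1-z_i)\Bigr].\label{eq:main-law}
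\end{align}
\end{thm}

The case $\mu=(1^r)$ of \eqref{eq:main} is \eqref{eq:borodin}. Its left-hand side does not depend on $q$ because $h_1$ only sees the first $M$ columns. Since the $P_\mu$ span all symmetric polynomials and the $z_i$ are bounded, \eqref{eq:main} recovers the whole Macdonald measure from the vertex model.

When $q=1$, the random $z_i$ are replaced by deterministic ones. In other words, the map $t^{-n(\mu)}P_\mu(\,\cdot\,;t^{-1})\mapsto\E\,\OO_\mu$ is \emph{multiplicative}. This property passes to the asymmetric simple exclusion process (ASEP) with any asymmetry, see Theorem \ref{thm:asep}. We state its consequences at the two extremes.

The first comes from $t=0$. Normalize the Airy sheet so that $\cS(0,y)+y^2$ is the Airy$_2$ process, and define $L_1=\cS(0,0)$ and
\begin{equation}\label{eq:Lk}
L_k=\sup_{x_1,\dots,x_{k-1}\ge0}\bigl(\cS(0,x_1)+\cS(x_1,x_2)+\dots+\cS(x_{k-1},0)\bigr),\qquad k\ge2.
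\end{equation}
All $k$ terms use the \emph{same} sheet. Let $u$ be the Hastings--McLeod function, that is, the solution of $u''(a)=au(a)+2u(a)^3$ with $u(a)\sim\mathrm{Ai}(a)$ as $a\to+\infty$. The distribution function of $L_1$ is given by the formula of Tracy--Widom \cite{TW}:
\begin{equation}\label{eq:TW}
F_2(s)=\exp\Bigl(-\int_s^\infty(a-s)\,u(a)^2\,da\Bigr).
\end{equation}

\begin{thm}\label{thm:airy}
For any $s_1\le s_2\le\dots\le s_k$,
\begin{equation}\label{eq:airy}
\PP\bigl(L_j\le s_1+\dots+s_j\ \text{ for all }j\le k\bigr)=\prod_{j=1}^kF_2(s_j).
\end{equation}
Equivalently, if $\{(a_i,w_i)\}$ is a Poisson process on $\R\times[0,\infty)$ with intensity $u(a)^2\,da\,dw$, then
\[
(L_k)_{k\ge1}\overset{d}{=}\Bigl(\sup_i\,(ka_i-w_i)\Bigr)_{k\ge1}.
\]
In particular, $L_k/k$ has the law of the maximum of $k$ independent GUE Tracy--Widom variables.
\end{thm}

Thus \eqref{eq:TW} is a void probability of a Poisson process that governs all the $L_k$ at once. The marginal law $F_2^2$ of $L_2/2$ is the one that Baik--Rains \cite{BR} found for last passage percolation with a point symmetry, and we do not regard it as new. Higher powers of $F_2$ have appeared for a different model in \cite{Bor99}.

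The second consequence comes from $t=1$. Let $\pi$ be the interchange permutation of $\Z$ at time $T$, built by swapping the contents of each pair of neighbouring sites at rate one. For $a\le0$, let $\ell(a)\ge0$ be the largest $k$ such that $\pi(a),\dots,\pi^k(a)$ are all positive. Let $z_1,z_2,\dots\in[0,1)$ be the eigenvalues of the Bessel kernel $e^{-s-s'}I_0(2\sqrt{ss'})$ on $L^2[0,T]$.

\begin{thm}\label{thm:stirring}
The multiset of the nonzero $\ell(a)$, $a\le0$, has the law of the multiset of the nonzero $\gamma_j$, where the $\gamma_j$ are independent and $\PP(\gamma_j\ge k)=z_j^k$.
\end{thm}

The size of this multiset is the current of the symmetric exclusion process, whose law was found by Derrida--Gerschenfeld \cite{DG}. We use their result to identify the $z_j$.

The proof of Theorem \ref{thm:main} realizes Macdonald's difference operators inside the lattice. Carrying a row around the cylinder multiplies its rapidity by $q$, while the Yang--Baxter equation permutes the rapidities. Such a pairing of exchange and cyclic relations is familiar from the quantum Knizhnik--Zamolodchikov equation and from lattice formulas for individual Macdonald polynomials \cite{KT,CGW,BW2}. Coloured lattices with identified sides were related to the shuffle algebra by Garbali--Zinn-Justin \cite{GZ} and Garbali--Gunna \cite{GG}. Our additional step is to introduce half-integer colours and round them in two ways. This converts a difference operator in the rapidities into an operator on functions of $h$, which can then be iterated.

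We do not obtain the finite-dimensional distributions of the Airy sheet, and we do not treat the positive temperature polymer limits of \cite{BW}.

\section{Preliminaries}

\subsection{The weights}
Let $R(z)$ be the linear operator on formal combinations of pairs of colours that fixes $(\alpha,\alpha)$ and acts on the other pairs by
\[
R(z)(\alpha,\beta)=(1-\theta)\,(\alpha,\beta)+\theta\,(\beta,\alpha),\qquad
\theta=\begin{cases}p(z),&\alpha<\beta,\\ t\,p(z),&\alpha>\beta.\end{cases}
\]
Averaging over the gate \eqref{eq:gates} gives $R(x_iy_j)$, acting from (left, bottom) to (top, right). This is the fundamental stochastic $R$-matrix of \cite[Section 2.1]{BW}, with the order of the colours reversed. If $R_k$ acts on the letters $k,k+1$ of a word, then
\begin{equation}\label{eq:YB}
R_1(w)R_2(zw)R_1(z)=R_2(z)R_1(zw)R_2(w),\qquad R(z)R(z^{-1})=1.
\end{equation}

We always read the edges that cross a cut from the top left to the bottom right. In particular, the left boundary is read from row $N$ down to row $1$. For a word $w$ in two letters, let $\ord(w)$ be the number of pairs of positions in which the smaller letter precedes the larger one. The measure $t^{\ord(w)}$ satisfies detailed balance for every $R_k(z)$, so it is preserved by these operators. This is the exchangeability property used in fusion \cite{BW1}. The words of length $m$ with $s$ smaller letters have total mass $\binom ms_t$.

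\subsection{Colour merging and the glued model}\label{ssec:glued}
We need a more general left boundary. Let colours range over $\frac12\Z_{\ge0}\cup\{\infty\}$, and let the colour $c_i$ enter row $i$. The gluing rule is unchanged.

Each gate is monotone in its inputs and commutes with every nondecreasing relabelling of the colours. Hence the set $E_\kappa$ of edges of colour at most $\kappa$ must be the set of occupied edges of the colourless model with the following inputs: the rows with $c_i\le\kappa$, and the columns $j$ such that the top edge of column $j+M$ lies in $E_{\kappa-1}$. Starting from $E_\kappa=\varnothing$ for $\kappa<0$, this defines an increasing family of sets. So the colouring exists and is unique. By conservation of paths, each $E_\kappa$ contains finitely many top edges, and at most $N$ outputs have finite colour.

The \emph{truncated} model keeps only the first $L$ columns. Its right boundary is free, and the bottom edges of its last $M$ columns are empty. If $L$ lies to the right of all top edges in $E_\kappa$, then by induction the truncation does not affect the colours up to $\kappa$. Therefore the law of the outputs of colour at most $\kappa$ converges as $L\to\infty$.

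This law is also continuous in $x=(x_1,\dots,x_N)$. To see this, build the gates from fixed independent uniform variables. If $q<1$, then $\sum_jy_j<\infty$, so a small change of $x$ leaves all gates unchanged with high probability. If $q=1$, there are almost surely infinitely many blocks of $N$ consecutive columns that consist only of turns. No path of colour at most $\kappa$ passes such a block once it lies to the right of all the entry points of these paths. So only finitely many gates matter, and they are unchanged under a sufficiently small change of $x$.

\subsection{Hall polynomials}
A function $F$ of a nonincreasing sequence $h=(h_1,h_2,\dots)$ of nonnegative integers is \emph{local} if it depends only on $h_1,\dots,h_K$ for some $K$. For such $F$, put $m_k=h_k-h_{k+1}$ for $k\le K$ and $m_{K+1}=h_{K+1}$, and define
\begin{equation}\label{eq:Delta}
(\Delta_rF)(h)=\sum_{s_1+\dots+s_{K+1}=r}t^{\sum_{k<l}s_k(m_l-s_l)}\prod_{k=1}^{K+1}\binom{m_k}{s_k}_t\,F(h_1-s_1,\dots,h_K-s_K).
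\end{equation}
The coefficient here is the $t^{\ord}$-mass of the words, cut into consecutive blocks of lengths $m_1,\dots,m_{K+1}$, that have $s_k$ smaller letters in block $k$. Hence $\Delta_rF$ does not depend on the choice of $K$. It is again local, and $\Delta_r1=\binom{h_1}r_t$.

Let $\Lambda$ be the algebra of symmetric functions over $\R$.

\begin{lem}\label{lem:hall}
For $0<t\le1$ there is an algebra homomorphism $f\mapsto\Delta_f$ from $\Lambda$ to operators on local functions, with $\Delta_{e_r}=t^{\binom r2}\Delta_r$. For $f=t^{-n(\mu)}P_\mu(\,\cdot\,;t^{-1})$ one has
\[
\Delta_f1=\OO_\mu,\qquad\Delta_f\one_{h_1=0}=\one_{h=\mu'}.
\]
\end{lem}

\begin{proof}
A local function is determined by its values at $h=\kappa'$, where $\kappa$ runs over partitions. Let $g^\kappa_{\mu\nu}(t)=g^\kappa_{\nu\mu}(t)$ be the Hall polynomials. For prime $t$ they count the subgroups of type $\mu$ and cotype $\nu$ in an abelian $t$-group of type $\kappa$. They are the structure constants of $\Lambda$ in the basis $t^{-n(\mu)}P_\mu(\,\cdot\,;t^{-1})$, see \cite[III, (3.4)]{Mac}. We therefore get a representation of $\Lambda$ by letting this basis element send $F$ to the function $\kappa'\mapsto\sum_\nu g^\kappa_{\mu\nu}(t)F(\nu')$.

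For $\mu=(1^r)$ the basis element is $t^{-\binom r2}e_r$. With $s_k=\kappa'_k-\nu'_k$ and $m_k=\kappa'_k-\kappa'_{k+1}$, formula \cite[II, (4.6)]{Mac} reads
\[
g^\kappa_{(1^r)\nu}(t)=t^{n(\kappa)-n(\nu)-\binom r2}\prod_k\binom{m_k}{s_k}_{1/t}=t^{\sum_{k<l}s_k(m_l-s_l)}\prod_k\binom{m_k}{s_k}_t,
\]
which matches \eqref{eq:Delta}. Next, $\sum_\nu g^\kappa_{\mu\nu}(t)$ counts all subgroups of type $\mu$, and Birkhoff's formula for this number is $\OO_\mu(\kappa')$, see \cite{But}. Both sides are polynomials in $t$, so they agree for all $t$. Finally, $g^\kappa_{\mu\varnothing}=\one_{\kappa=\mu}$.
\end{proof}

\subsection{Macdonald difference operators}
For $I\subset\{1,\dots,N\}$, let $\mathsf T_I$ multiply each $x_i$, $i\in I$, by $q$, and put
\[
A_I(x)=\prod_{i\in I,\ j\notin I}\frac{tx_i-x_j}{x_i-x_j},\qquad D_r=\sum_{|I|=r}A_I(x)\,\mathsf T_I.
\]
For $0<q,t<1$ we have, see \cite[Chapter VI]{Mac},
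\begin{equation}\label{eq:eigen}
t^{\binom r2}D_rP_\lambda(x;q,t)=e_r(q^{\lambda_1}t^{N-1},\dots,q^{\lambda_N})\,P_\lambda(x;q,t).
\end{equation}
At $t=0$ the eigenvalue of $D_r$ is $q^{\lambda_{N-r+1}+\dots+\lambda_N}$, for $r\le N$. The normalization $\Pi$ of the Macdonald measure satisfies
\begin{equation}\label{eq:Pi}
\Pi=\sum_\lambda P_\lambda(x)Q_\lambda(y)=\prod_{i=1}^N\prod_{j=1}^M\frac{(tx_iy_j;q)_\infty}{(x_iy_j;q)_\infty},\qquad
\frac{\mathsf T_I\Pi}{\Pi}=\prod_{i\in I}\varphi(x_i),\qquad\varphi(x):=\prod_{j=1}^Mp(xy_j).
\end{equation}

\section{Recursive relations}

Throughout this section $F$ is a fixed local function. For $c\in\{0,1\}^N$, consider the glued model with left boundary $c$ and define
\[
h^c_k=N-\#\{\text{outputs of colour}\le k\},\qquad
\Psi_c(x)=\E\bigl[\one\{\text{no output has colour }0\}\,F(h^c_1,h^c_2,\dots)\bigr].
\]
The colouring for $c=(1^N)$ is the original one with all colours raised by one, so
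\begin{equation}\label{eq:ones}
\Psi_{(1^N)}(x)=\E F(h).
\end{equation}
We will evaluate $\sum_ct^{\ord(c)}\Psi_c$ in two ways, the sum being over all $c$ with $r$ zeros. By our reading convention, $\ord(c)=\#\{i>j:c_i=0,\ c_j=1\}$.

\subsection{Exchanging rows}
Extend $c\mapsto\Psi_c(x)$ to a linear functional $\Psi(x)$ on the space with basis $\{\delta_c\}$. Let $R^{(i)}(z)$ be $R(z)$ acting on the pair $(c_{i+1},c_i)$, and let $\mathfrak s_i$ swap $x_i$ and $x_{i+1}$.

\begin{lem}\label{lem:exchange}
If $x_{i+1}\ne tx_i$, then $\Psi(x)\circ R^{(i)}(x_i/x_{i+1})=\Psi(\mathfrak s_ix)$. In particular, $\E F(h)$ is symmetric in $x$.
\end{lem}

\begin{proof}
It suffices to treat the truncated model. Since every choice of gates admits exactly one colouring, the probability of a colouring that obeys the boundary conditions is the product of its vertex weights. Only finitely many colourings occur. Fix the colours of all top and bottom edges. This fixes the observable and takes care of the gluing rule. Attach $R^{(i)}(x_i/x_{i+1})$ to the left ends of rows $i$ and $i+1$, and move it through the columns using \eqref{eq:YB} with $w=x_{i+1}y_j$. The two rapidities get exchanged. At the free right boundary the extra vertex disappears, because its weights sum to one. Now sum over the top and bottom colours. The last claim follows from \eqref{eq:ones} and continuity, as $R^{(i)}$ fixes $\delta_{(1^N)}$.
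\end{proof}

\subsection{Carrying a row around the cylinder}

\begin{lem}\label{lem:rotate}
We have
\[
\Psi_{(c_1,\dots,c_{N-1},0)}(x_1,\dots,x_N)=\varphi(x_N)\,\Psi_{(1,c_1,\dots,c_{N-1})}(qx_N,x_1,\dots,x_{N-1}).
\]
\end{lem}

\begin{proof}
We work in the untruncated model. Remove the first $M$ gates of the top row, shift the rest of this row $M$ steps to the left, and place it underneath row $1$. Since $x_Ny_{j+M}=qx_Ny_j$, we obtain a new array of gates with row rapidities $(qx_N,x_1,\dots,x_{N-1})$. Colour it as a glued model with left boundary $(1,c_1,\dots,c_{N-1})$. Let $\mathcal A$ be the event that none of the removed gates is a turn. It has probability $\varphi(x_N)$ and is independent of the new array.

Suppose that the old model has no output of colour $0$. Then the colour $0$ entering the top row passes horizontally through the first $M$ vertices. So $\mathcal A$ holds, and the outputs equal the colours that enter these vertices from below. Raise by one the colours of all edges incident to the moved gates, and keep the colours in the other rows. The old gluing rule says that the top edges of the moved row now match the bottom edges of the old row $1$. The bottom edge of the moved row in column $j$ carries one plus the colour that leaves the old row $N-1$ in column $j+M$, which is the new gluing rule. By uniqueness we have produced the colouring of the new model, and its outputs are the same as before.

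Conversely, suppose that $\mathcal A$ holds and that the new model has no output of colour $0$. A cross or a sort that receives $0$ from the left sends $0$ to the right and lets the other colour go up. So the construction can be reversed, and it gives the colouring of the old model, again with the same outputs. Taking expectations proves the lemma.
\end{proof}

\begin{prop}\label{prop:rows}
For generic $x$,
\[
\sum_{c\text{ with $r$ zeros}}t^{\ord(c)}\,\Psi_c(x)=\sum_{|I|=r}A_I(x)\prod_{i\in I}\varphi(x_i)\cdot\mathsf T_I\,\E F(h).
\]
\end{prop}

\begin{proof}
Let $V$ be the span, over the rational functions of $x$, of the $\delta_c$ with $r$ zeros. By \eqref{eq:YB}, the maps $v(x)\mapsto R^{(i)}(x_i/x_{i+1})\,v(\mathfrak s_ix)$ generate a semilinear action of the symmetric group $\mathfrak S_N$ on $V$. Lemma \ref{lem:exchange} says that $v\mapsto\Psi(x)v(x)$ intertwines this action with the permutation of variables.

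The vector $\delta_{(1^{N-r},0^r)}$ is fixed by $\mathfrak S_{N-r}\times\mathfrak S_r$. Let $v_I$ be its image under any permutation that maps $\{N-r+1,\dots,N\}$ onto $I$. Applying Lemma \ref{lem:rotate} $r$ times to this vector, then \eqref{eq:ones} and the symmetry of $\E F(h)$, and finally permuting the variables, we get
\[
\Psi(x)\,v_I=\prod_{i\in I}\varphi(x_i)\cdot\mathsf T_I\,\E F(h).
\]
It remains to prove that $\sum_ct^{\ord(c)}\delta_c=\sum_IA_Iv_I$.

Let $c(I)$ be the word with zeros at the positions in $I$. The shortest permutation defining $v_I$ has length $r(N-r)-\ord(c(I))$, and each factor $R^{(i)}$ changes $\ord$ by at most one. Hence $v_I$ is a nonzero multiple of $\delta_{c(I)}$, coming from the term in which every factor swaps, plus a combination of $\delta_c$ with $\ord(c)>\ord(c(I))$. So the $v_I$ form a basis of $V$, and we may write $\sum_ct^{\ord(c)}\delta_c=\sum_IB_Iv_I$.

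The left-hand side is $\mathfrak S_N$-invariant, so $B_{w(I)}=w(B_I)$ for all $w\in\mathfrak S_N$. The vector $\delta_{(0^r,1^{N-r})}$, which has $\ord=0$, occurs only in $v_{\{1,\dots,r\}}$. Its coefficient there is $\prod_{i\le r<j}p(x_i/x_j)=1/A_{\{1,\dots,r\}}$. Thus $B_I=A_I$ for $I=\{1,\dots,r\}$, and hence for all $I$.
\end{proof}

\subsection{Colour splitting}

\begin{prop}\label{prop:split}
We have $\displaystyle\sum_{c\text{ with $r$ zeros}}t^{\ord(c)}\,\Psi_c(x)=\E\,(\Delta_rF)(h)$.
\end{prop}

\begin{proof}
Again it suffices to treat the truncated model. Let $F$ depend on $h_1,\dots,h_K$. Give $c$ the weight $t^{\ord(c)}$, independently of the gates, and consider the colouring whose left boundary is $c/2\in\{0,\frac12\}^N$. The maps $\lfloor\cdot\rfloor$ and $\lceil\cdot\rceil$ are nondecreasing and commute with adding one. Therefore rounding all colours down gives the colouring $\omega$ with left boundary $(0^N)$, and rounding them up gives the colouring with left boundary $c$. Call an edge of $\omega$-colour $k<\infty$ \emph{early} if its unrounded colour is $k$, and \emph{late} if it is $k+\frac12$.

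Condition on $\omega$. This imposes a separate condition on each gate, and no condition on $c$. At a vertex whose two incoming $\omega$-colours differ, $\omega$ tells where each of them goes, and the labels early and late are simply carried along. At a vertex whose two incoming $\omega$-colours agree, the condition is empty, so the two labels are updated by $R(x_iy_j)$, independently of everything else.

We now reveal the labels of the $\omega$-colours $k=0,1,\dots,K$ in turn. For each $k$ we sweep a cut across the rectangle, one vertex at a time, from the left and bottom sides to the top and right sides. During the sweep we keep a word of $N$ labels, made of three consecutive parts:
\begin{enumerate}
\item the outputs of colour $0$, then those of colour $1$, and so on up to $k-1$;
\item the edges of colour $k$ that cross the cut;
\item the edges on the right side of colour $k-1$, then those of colour $k-2$, and so on down to $0$.
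\end{enumerate}
Initially this is the word $c$, with early playing the role of the smaller letter. When the cut passes a vertex, either the word does not change, or two adjacent letters are updated by $R$ using a gate that has not been used before. At the end of the sweep, part (2) lists the outputs of colour $k$, then the other top edges of colour $k$, then the right edges of colour $k$. The first group joins part (1) and the last group joins part (3). By the gluing rule, the middle group is the list of the bottom edges of colour $k+1$, in the same order and with the same labels. So the word does not change when the next sweep starts. Consequently it has the distribution $t^{\ord}$ at all times.

At the end, the word consists of blocks of lengths $m_0=N-h_1,\ m_1,\dots,m_K$, formed by the outputs of colours $0,1,\dots,K$, and of one last block of length $m_{K+1}=h_{K+1}$. Let $s_k$ be the number of early letters in block $k$. After rounding up, the number of outputs of colour at most $k$ is $m_0+\dots+m_{k-1}+s_k$. Hence no output has colour $0$ exactly when $s_0=0$, and $h^c_k=h_k-s_k$ for $1\le k\le K$. An initial block of late letters contributes nothing to $\ord$. Summing over $s_1,\dots,s_{K+1}$ thus gives \eqref{eq:Delta}, and it remains to average over $\omega$.
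\end{proof}

\section{Observables of the glued model}

\subsection{The main result}
Propositions \ref{prop:rows} and \ref{prop:split} combine into the following statement.

\begin{thm}\label{thm:recursion}
Let $0\le t<1$ and $0<q\le1$. For every local function $F$, every $r\ge0$ and generic $x$,
\begin{equation}\label{eq:recursion}
\E\,(\Delta_rF)(h)=\sum_{|I|=r}A_I(x)\prod_{i\in I}\varphi(x_i)\cdot\mathsf T_I\,\E F(h).
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:Pi}, relation \eqref{eq:recursion} can be written as $\Pi\cdot\E\,\Delta_rF=D_r(\Pi\cdot\E F)$. Iterating from $F=1$, we obtain
\begin{equation}\label{eq:iterate}
\E\,(\Delta_{r_1}\cdots\Delta_{r_k}1)=\Pi^{-1}D_{r_1}\cdots D_{r_k}\Pi.
\end{equation}
Each $D_r$ is a finite combination of shifts that preserve the domain of convergence of the series in \eqref{eq:Pi}, so it may be applied term by term. By \eqref{eq:eigen} and linearity,
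\begin{equation}\label{eq:allf}
\E\,(\Delta_f1)(h)=\EM\,f(z_1,\dots,z_N)\qquad\text{for all }f\in\Lambda.
\end{equation}
Both sides are continuous in $x$, so genericity is no longer needed. Lemma \ref{lem:hall} now gives \eqref{eq:main}.

On sequences with $h_1\le N$, the $t$-binomial theorem gives $\one_{h_1=0}=\sum_{r=0}^N(-1)^r\Delta_{e_r}1$. Taking $f=t^{-n(\mu)}P_\mu(\,\cdot\,;t^{-1})\sum_{r=0}^N(-1)^re_r$ in \eqref{eq:allf} and using Lemma \ref{lem:hall} once more, we get \eqref{eq:main-law}.
\end{proof}

\begin{rmk}
For $N=M=1$ the theorem can be checked by hand. The event $h_k=1$ occurs when the entering path goes straight through $k$ columns. Its probability is $p(xy)p(qxy)\cdots p(q^{k-1}xy)$, and this equals $\EM\,q^{k\lambda_1}$ by \eqref{eq:Pi}.
\end{rmk}

\subsection{The periodic case}
At $q=1$ the shifts $\mathsf T_I$ are trivial, so the right-hand side of \eqref{eq:recursion} is a multiple of $\E F(h)$. The multiplier is found by taking $F=1$. Using continuity in $x$, we arrive at

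\begin{cor}\label{cor:periodic}
If $q=1$, then for all admissible rapidities and all $r_1,\dots,r_k\ge0$,
\begin{equation}\label{eq:mult}
\E\,(\Delta_{r_1}\cdots\Delta_{r_k}1)(h)=\prod_{j=1}^k\E\binom{h_1}{r_j}_t.
\end{equation}
\end{cor}

\subsection{The totally asymmetric case}
Write $H_j=h_1+\dots+h_j$.

\begin{lem}\label{lem:zero}
If $t=0$ and $r_1\ge\dots\ge r_k\ge0$, then $\Delta_{r_1}\cdots\Delta_{r_k}1$ is the indicator of the event that $H_j\ge r_1+\dots+r_j$ for all $j\le k$.
\end{lem}

\begin{proof}
This is the greedy argument behind the Gale--Ryser theorem. At $t=0$, only the word whose $r$ smaller letters come last contributes to \eqref{eq:Delta}. It exists if $h_1\ge r$, and it has $s_1+\dots+s_j=(r-h_{j+1})_+$. Thus
\[
(\Delta_rF)(h)=\one_{H_1\ge r}\,F(\tilde h),\qquad\tilde H_j=\min(H_j,\,H_{j+1}-r).
\]
By induction on $k$, the function in the lemma is the indicator of $H_1\ge r_1$ together with
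\[
H_{j+1}\ge r_1+\dots+r_{j+1}\quad\text{and}\quad H_j\ge r_2+\dots+r_{j+1},\qquad1\le j<k.
\]
The inequalities of the second kind follow from $H_j\ge r_1+\dots+r_j$, because $r_1\ge r_{j+1}$.
\end{proof}

Together with \eqref{eq:iterate}, this shows that the totally asymmetric model already encodes the whole $q$-Whittaker measure.

\begin{cor}
If $t=0$, $q<1$ and $N\ge r_1\ge\dots\ge r_k\ge1$, then
\[
\PP\bigl(H_j\ge r_1+\dots+r_j\ \text{ for all }j\le k\bigr)=\EM\prod_{j=1}^kq^{\lambda_{N-r_j+1}+\dots+\lambda_N}.
\]
\end{cor}

\section{Limit to exclusion processes}

\subsection{The ASEP}
Fix $0\le t\le1$ and $T>0$. On each edge of $\Z$, place independent rate one Poisson marks in the time interval $[0,T]$. Independently, each mark is a \emph{cross} with probability $t$ and a \emph{sort} otherwise. A cross swaps the contents of the two sites. A sort moves a particle from the left site to the right one if the latter is empty. This is the ASEP with right rate $1$ and left rate $t$. Let $\Phi$ be the resulting random map on subsets of $\Z$. We apply the same map $\Phi$ repeatedly, refilling the left half-line each time:
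\begin{equation}\label{eq:eta}
\eta_0=\varnothing,\qquad\eta_k=\Phi(\Z_{\le0}\cup\eta_{k-1})\cap\Z_{>0},\qquad h_k=|\eta_k|-|\eta_{k-1}|.
\end{equation}
Here $h_1$ is the current through the edge $(0,1)$ for the step initial condition.

\begin{thm}\label{thm:asep}
For all $0\le t\le1$, the sequence \eqref{eq:eta} is nonincreasing and satisfies \eqref{eq:mult}. In particular, for $t>0$ the linear functional $t^{-n(\mu)}P_\mu(\,\cdot\,;t^{-1})\mapsto\E\,\OO_\mu(h)$ on $\Lambda$ is multiplicative.
\end{thm}

\begin{proof}
Assume first that $t<1$. Take the glued model with $q=1$, $M=N>T$, and equal rapidities such that $p(x_iy_j)=T/N$. Regard the gate in row $i$ and column $j$ as acting on the pair of sites $(j-i,j-i+1)$. Its left and top edges describe the first site, and its bottom and right edges describe the second. A turn then does nothing, while crosses and sorts act as the marks above. The left boundary supplies the initial contents of the sites $1-N,\dots,0$, and the outputs are their final contents. The gluing rule identifies the final content of each positive site with its initial content, raising the colour by one.

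Hence the sets $\eta_k$ of columns with bottom colour at most $k$ obey the recursion \eqref{eq:eta}, with $\Phi$ replaced by these $N$ sweeps. Since no path escapes to infinity when $q=1$, conservation of paths gives $h_k=|\eta_k|-|\eta_{k-1}|$.

As $N\to\infty$, the nontrivial gates on any fixed finite set of edges, together with their order, converge in total variation to the Poisson marks. Almost surely there is an unmarked edge on each side of the origin, and the whole sequence $h$ is determined by the marks between these two edges. So the law of $h$ converges in total variation. The functions in \eqref{eq:mult} are bounded for $t<1$, so \eqref{eq:mult} passes to the limit.

Finally, let $t\uparrow1$. The law of $h$ converges for the same reason. The functions in \eqref{eq:mult} are continuous in $t$ and bounded by a power of $1+h_1$, and $h_1$ is at most the number of marks on the edge $(0,1)$. Dominated convergence completes the proof.
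\end{proof}

\subsection{The symmetric case}
For $t=1$, Derrida--Gerschenfeld \cite[(30)--(34) and Appendix B]{DG} showed that, for small $\zeta$,
\[
\log\E(1+\zeta)^{h_1}=-\sum_{n\ge1}\frac{(-\zeta)^n}{n}\int_{[0,T]^n}\prod_{k=1}^ne^{-2s_k}I_0\bigl(2\sqrt{s_ks_{k+1}}\bigr)\,ds,\qquad s_{n+1}=s_1.
\]
(We have written their contour integrals as Bessel functions.) The kernel $e^{-s-s'}I_0(2\sqrt{ss'})=\sum_ne^{-s-s'}(ss')^n/n!^2$ is continuous and positive semidefinite, and its integral over $s'\in[0,\infty)$ equals one. So its eigenvalues $z_j$ on $[0,T]$ are summable and lie in $[0,1)$, and the formula says that $\E\binom{h_1}r=e_r(z_1,z_2,\dots)$.

\begin{proof}[Proof of Theorem \ref{thm:stirring}]
At $t=1$ we have $\Phi(\eta)=\pi(\eta)$, and so $h_k=\#\{a\le0:\ell(a)\ge k\}$. The function $P_\mu(\,\cdot\,;1)$ is the monomial symmetric function $m_\mu$. Theorem \ref{thm:asep} therefore gives $\E\,\OO_\mu(h)=m_\mu(z_1,z_2,\dots)$.

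Now let $\hat h_k=\#\{j:\gamma_j\ge k\}$. At $t=1$, the number $\OO_\mu(\hat h)$ counts the distinct rearrangements $(\alpha_j)$ of $(\mu_1,\mu_2,\dots,0,0,\dots)$ with $\alpha_j\le\gamma_j$ for all $j$, as one sees by placing the largest parts first. Hence $\E\,\OO_\mu(\hat h)=m_\mu(z_1,z_2,\dots)$ as well.

On nonincreasing sequences, $\OO_\mu$ at $t=1$ agrees with a polynomial whose top degree term is a nonzero multiple of $\prod_kh_k^{\mu'_k-\mu'_{k+1}}$. These polynomials span all polynomials, so $h$ and $\hat h$ have the same joint moments. Their coordinates have finite exponential moments, so the two laws coincide.
\end{proof}

\section{Limit to the Airy sheet}

In this section $t=0$, and $x,y$ denote real coordinates.

\subsection{A variational formula}
For $a,b\in\Z$ let $G(a,b)=|\Phi(\Z_{\le a})\cap\Z_{>b}|$. Take $T=2\delta^{-3}$ and define
\[
\cS_\delta(x,y)=\delta\bigl(\delta^{-3}-(b-a)-2G(a,b)\bigr),\qquad x=\tfrac12\delta^2a,\quad y=\tfrac12\delta^2b,
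\]
with bilinear interpolation between these lattice points. We use the following theorem of Aggarwal--Corwin--Hegde \cite{ACH}, in the case of zero left rate and zero velocity; see also Dauvergne--Vir\'ag \cite{DV}. \emph{As $\delta\to0$, $\cS_\delta$ converges in law to $\cS$, uniformly on compact sets.}

A height function of a particle configuration is a function $g:\Z\to\Z$ such that $g(b-1)-g(b)$ is the occupation number of the site $b$. A mark on the edge $(b,b+1)$ replaces $g(b)$ by $\min(g(b-1),g(b+1)+1)$. This evolution commutes with adding constants and with taking minima, which is Sepp\"al\"ainen's envelope property \cite{Sep}. It takes $(a-\cdot)_+$ to $G(a,\cdot)$.

If a configuration contains $\Z_{\le0}$, then its height function satisfies $g(b)=\min_{a\ge0}(g(a)+(a-b)_+)$ for all $b$. At time $T$ it therefore equals $\min_{a\ge0}(g(a)+G(a,b))$. Iterating along \eqref{eq:eta}, we find
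\[
H_k=|\eta_k|=\min_{a_1,\dots,a_{k-1}\ge0}\bigl(G(0,a_1)+G(a_1,a_2)+\dots+G(a_{k-1},0)\bigr).
\]
Since the terms $b-a$ telescope, this can be rewritten as
\begin{equation}\label{eq:prelimit}
L_k^\delta:=\delta(k\delta^{-3}-2H_k)=\max_{x_1,\dots,x_{k-1}\ge0}\bigl(\cS_\delta(0,x_1)+\dots+\cS_\delta(x_{k-1},0)\bigr).
\end{equation}

\subsection{A tail bound}
To pass to the limit in \eqref{eq:prelimit} we must confine the maximizers. The proof below uses an exponential moment identity of the kind found by Rains \cite{Rai} and applied to tail bounds in \cite{EJS}.

\begin{lem}\label{lem:tail}
For each $\varepsilon>0$, the variables $\sup_{x,y}\bigl(\cS_\delta(x,y)+|x-y|-\varepsilon|x|\bigr)$ are tight as $\delta\to0$.
\end{lem}

\begin{proof}
The law of $\cS_\delta$ is invariant under diagonal lattice translations. By reflection combined with the exchange of particles and holes, it is also invariant under $(x,y)\mapsto(-x,-y)$. By a union bound over unit intervals of $x$, it therefore suffices to show that
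\[
Y=\sup_{|x|\le1,\ y\ge0}\bigl(\cS_\delta(x,y)+y\bigr)
\]
satisfies $\PP(Y>m)\le Ce^{-cm}$, with $C,c>0$ independent of small $\delta$. We may restrict to lattice points.

Let $\rho=\frac12-\delta$ and $\rho'=\frac12-2\delta$. Let $\nu$ be the Bernoulli product measure with density $\rho$ on $\Z_{\le0}$ and $\rho'$ on $\Z_{>0}$. Run the process from $\xi\sim\nu$, independent of the marks, and let $J$ be the number of jumps across the edge $(0,1)$. We claim that
\begin{equation}\label{eq:rains}
\E\,e^{-\theta J}=e^{-(\rho-\rho')T},\qquad\theta=\log\frac{\rho(1-\rho')}{\rho'(1-\rho)}=4\delta+O(\delta^3).
\end{equation}
Consider first the process on the segment $[-L,L]$ with entry rate $\rho$ and exit rate $1-\rho'$. Weight the jumps across $(0,1)$ by $e^{-\theta}$, and apply the resulting forward generator to $\nu$ at a configuration $\xi$. After division by $\nu(\xi)$, every edge $(b,b+1)$ contributes $\xi_{b+1}-\xi_b$; for the edge $(0,1)$ this is due to the choice of $\theta$. The left end contributes $\xi_{-L}-\rho$, and the right end contributes $\rho'-\xi_L$. The sum is $\rho'-\rho$, so $\nu$ is an eigenmeasure and \eqref{eq:rains} holds on the segment. Bounded convergence as $L\to\infty$ gives it on $\Z$.

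Put $X=\delta(\delta^{-3}-2J)$. By \eqref{eq:rains}, $\E\exp\bigl(\frac{\theta}{2\delta}X\bigr)=O(1)$, so $X$ has a uniformly exponential upper tail.

For a configuration $\xi$, let $W_\xi$ be the walk with $W_\xi(0)=0$ and $W_\xi(b)-W_\xi(b-1)=1-2\xi_b$. Let $g_0$ be the height function of $\xi$ with $g_0(0)=0$, and let $g_T$ be its evolution. Then $2g_0(a)+a=W_\xi(a)$ and $2g_T(b)+b=2J+W_{\Phi(\xi)}(b)$. Since $g_0\le g_0(a)+(a-\cdot)_+$, we have $g_T(b)\le g_0(a)+G(a,b)$. In the scaled variables this says
\[
\cS_\delta(x,y)+y\le X+\delta W_\xi(a)+\delta\bigl(\tfrac12\delta b-W_{\Phi(\xi)}(b)\bigr).
\]
The maximum of the second term over $|a|\le2\delta^{-2}+1$ has a uniformly Gaussian upper tail. By monotonicity and the stationarity of Bernoulli measures, $\Phi(\xi)$ is dominated by a Bernoulli configuration of density $\rho$. Hence, for $b\ge0$, $W_{\Phi(\xi)}$ dominates a simple random walk with mean step $2\delta$. So the supremum of the third term over $b\ge0$ has a uniformly exponential upper tail. The three bounds together give the bound on $Y$.
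\end{proof}

\subsection{Proof of Theorem \ref{thm:airy}}
Fix $k$, and let $C_\delta$ be the supremum in Lemma \ref{lem:tail} with $\varepsilon=1/k$. If $\max_jx_j=R$, then the path $0,x_1,\dots,x_{k-1},0$ has total variation at least $2R$. The sum in \eqref{eq:prelimit} is then at most $kC_\delta-R$. On the other hand, $L^\delta_k\ge k\,\cS_\delta(0,0)$. Hence the maximizers in \eqref{eq:prelimit} are tight. The supremum in Lemma \ref{lem:tail} is almost surely finite for $\cS$ as well, by convergence on compact sets, so the same confinement applies to \eqref{eq:Lk}. It follows that $(L^\delta_1,\dots,L^\delta_k)$ converges in law to $(L_1,\dots,L_k)$.

Given $s_1\le\dots\le s_k$, put $r_j=\lceil(\delta^{-3}-\delta^{-1}s_j)/2\rceil$, so that $r_1\ge\dots\ge r_k\ge0$ for small $\delta$. Theorem \ref{thm:asep} and Lemma \ref{lem:zero} give
\[
\PP\bigl(H_j\ge r_1+\dots+r_j\ \text{ for all }j\le k\bigr)=\prod_{j=1}^k\PP(h_1\ge r_j)\longrightarrow\prod_{j=1}^kF_2(s_j).
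\]
The event on the left has the form $L_j^\delta\le s_1+\dots+s_j+O(\delta)$ for all $j\le k$. Shifting all the $s_j$ slightly up and down and using the continuity of $F_2$, we obtain \eqref{eq:airy}.

Next let $\hat L_j=\sup_i(ja_i-w_i)$. We have $\hat L_j\le s_1+\dots+s_j$ for all $j\le k$ exactly when no Poisson point satisfies
\[
0\le w<\max_{0\le j\le k}\,(ja-s_1-\dots-s_j)=\sum_{j=1}^k(a-s_j)_+.
\]
By \eqref{eq:TW}, this has probability $\prod_jF_2(s_j)$. So $\hat L$ also satisfies \eqref{eq:airy}.

Set $L_0=\hat L_0=0$. Both sequences are convex: $L$ because $h$ is nonincreasing, and $\hat L$ because for $j\ge1$ it is a supremum of affine functions of $j$ that are nonpositive at $j=0$. For a convex sequence that starts at $0$, the constraints $L_j\le c_j$, $j\le k$, are unchanged if $(0,c_1,\dots,c_k)$ is replaced by its greatest convex minorant. Thus \eqref{eq:airy} determines all the joint distribution functions, and $L\overset{d}{=}\hat L$. Finally, by convexity $L_k\le ks$ implies $L_j\le js$ for all $j\le k$. Hence $\PP(L_k\le ks)=F_2(s)^k$. \qed

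\begin{thebibliography}{KMMO}

\bibitem[ACH]{ACH} A.~Aggarwal, I.~Corwin, M.~Hegde, \emph{Scaling limit of the colored ASEP and stochastic six-vertex models}, arXiv:2403.01341.

\bibitem[BR]{BR} J.~Baik, E.~M.~Rains, \emph{The asymptotics of monotone subsequences of involutions}, Duke Math. J. 109 (2001).

\bibitem[B1]{Bor99} A.~Borodin, \emph{Longest increasing subsequences of random colored permutations}, Electron. J. Combin. 6 (1999).

\bibitem[B2]{Bor} A.~Borodin, \emph{Stochastic higher spin six vertex model and Macdonald measures}, J. Math. Phys. 59 (2018).

\bibitem[BBW]{BBW} A.~Borodin, A.~Bufetov, M.~Wheeler, \emph{Between the stochastic six vertex model and Hall--Littlewood processes}, arXiv:1611.09486.

\bibitem[BC]{BC} A.~Borodin, I.~Corwin, \emph{Macdonald processes}, Probab. Theory Related Fields 158 (2014).

\bibitem[BGW]{BGW} A.~Borodin, V.~Gorin, M.~Wheeler, \emph{Shift-invariance for vertex models and polymers}, Proc. Lond. Math. Soc. 124 (2022).

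\bibitem[BO]{BO} A.~Borodin, G.~Olshanski, \emph{The ASEP and determinantal point processes}, Comm. Math. Phys. 353 (2017).

\bibitem[BW1]{BW1} A.~Borodin, M.~Wheeler, \emph{Coloured stochastic vertex models and their spectral theory}, arXiv:1808.01866.

\bibitem[BW2]{BW2} A.~Borodin, M.~Wheeler, \emph{Nonsymmetric Macdonald polynomials via integrable vertex models}, arXiv:1904.06804.

\bibitem[BW3]{BW} A.~Borodin, M.~Wheeler, \emph{Observables of coloured stochastic vertex models and their polymer limits}, arXiv:2001.04913.

\bibitem[BK]{BK} A.~Bufetov, S.~Korotkikh, \emph{Observables of stochastic colored vertex models and local relation}, Comm. Math. Phys. 386 (2021).

\bibitem[Bu]{But} L.~M.~Butler, \emph{Subgroup lattices and symmetric functions}, Mem. Amer. Math. Soc. 112 (1994).

\bibitem[CGW]{CGW} L.~Cantini, J.~de~Gier, M.~Wheeler, \emph{Matrix product formula for Macdonald polynomials}, J. Phys. A 48 (2015).

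\bibitem[D]{Dau} D.~Dauvergne, \emph{Hidden invariance of last passage percolation and directed polymers}, Ann. Probab. 50 (2022).

\bibitem[DOV]{DOV} D.~Dauvergne, J.~Ortmann, B.~Vir\'ag, \emph{The directed landscape}, Acta Math. 229 (2022).

\bibitem[DS]{DS} D.~Dauvergne, F.~Syed, \emph{Down-the-middle isometries for the Airy and KPZ sheets}, arXiv:2609.26902.

\bibitem[DV]{DV} D.~Dauvergne, B.~Vir\'ag, \emph{The scaling limit of the longest increasing subsequence}, arXiv:2104.08210.

\bibitem[DG]{DG} B.~Derrida, A.~Gerschenfeld, \emph{Current fluctuations of the one dimensional symmetric simple exclusion process with a step initial condition}, J. Stat. Phys. 136 (2009), arXiv:0902.2364.

\bibitem[EJS]{EJS} E.~Emrah, C.~Janjigian, T.~Sepp\"al\"ainen, \emph{Right-tail moderate deviations in the exponential last-passage percolation}, arXiv:2004.04285.

\bibitem[GG]{GG} A.~Garbali, A.~Gunna, \emph{Shuffle algebras, lattice paths and Macdonald functions}, preprint (2023).

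\bibitem[GZ]{GZ} A.~Garbali, P.~Zinn-Justin, \emph{Shuffle algebras, lattice paths and the commuting scheme}, arXiv:2110.07155.

\bibitem[GS]{GS} L.-H.~Gwa, H.~Spohn, \emph{Six-vertex model, roughened surfaces, and an asymmetric spin Hamiltonian}, Phys. Rev. Lett. 68 (1992).

\bibitem[IMS]{IMS} T.~Imamura, M.~Mucciconi, T.~Sasamoto, \emph{Skew RSK dynamics: Greene invariants, affine crystals and applications to $q$-Whittaker polynomials}, Forum Math. Pi 11 (2023).

\bibitem[KT]{KT} M.~Kasatani, Y.~Takeyama, \emph{The quantum Knizhnik--Zamolodchikov equation and non-symmetric Macdonald polynomials}, Funkcial. Ekvac. 50 (2007).

\bibitem[KMMO]{KMMO} A.~Kuniba, V.~Mangazeev, S.~Maruyama, M.~Okado, \emph{Stochastic $R$ matrix for $U_q(A_n^{(1)})$}, Nuclear Phys. B 913 (2016).

\bibitem[M]{Mac} I.~G.~Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

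\bibitem[MQR]{MQR} K.~Matetski, J.~Quastel, D.~Remenik, \emph{The KPZ fixed point}, Acta Math. 227 (2021).

\bibitem[R]{Rai} E.~M.~Rains, \emph{A mean identity for longest increasing subsequence problems}, arXiv:math/0004082.

\bibitem[S]{Sep} T.~Sepp\"al\"ainen, \emph{Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process}, Ann. Probab. 27 (1999).

\bibitem[TW]{TW} C.~A.~Tracy, H.~Widom, \emph{Level-spacing distributions and the Airy kernel}, Comm. Math. Phys. 159 (1994).

\end{thebibliography}

\end{document}
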